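\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\mL{\mathbb L}\def\mB{\mathbb B}\def\mI{\mathbb I}
\def\sA{\mathscr A}\def\sB{\mathscr B}\def\sK{\mathscr K}
\def\sL{\mathscr L}\def\sG{\mathscr G}\def\sF{\mathscr F}
\def\cM{\mathcal M}\def\eps{\varepsilon}\def\p{\partial}
\def\d{\mathrm d}\def\e{\mathrm e}
\allowdisplaybreaks

\begin{document}

\title[The sharp threshold for SDEs with jumps]{The sharp regularity threshold for strong solutions of SDEs with stable-like jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

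\begin{abstract}
We prove strong well-posedness for SDEs driven by multiplicative $\alpha$-stable-like noise, $\alpha\in(0,2)$, with a Sobolev jump coefficient and a drift in $L^q_tB^{1-\alpha/2}_{p,\infty}$, where $p>2$ and $\frac dp+\frac\alpha q<\frac\alpha2$. The L\'evy measure may be singular. We then show that the exponent $1-\frac\alpha2$ cannot be lowered when $d\geq2$: there is a time-independent drift which misses $C^{1-\alpha/2}$ by an arbitrarily small power of a logarithm, and for which the equation has a unique weak solution but no strong one. Hence, for $d\geq2$, the equation $\d X_t=b(X_t)\d t+\d L_t$ is strongly well-posed for all $b\in C^\beta_b$ if and only if $\beta\geq1-\frac\alpha2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a Poisson random measure on $\R_+\times\R^d$ with intensity $\d t\,\nu(\d z)$, relative to a filtration $(\sF_t)$ with the usual properties, and let $\tilde N$ be its compensated version. Given $R>0$ and Borel functions $b,g$ with values in $\R^d$, we study the equation
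\begin{equation}\label{sde}
\d X_t=b_t(X_t)\d t+\int_{|z|<R}g_t(X_{t-},z)\tilde N(\d t,\d z)+\int_{|z|\geq R}g_t(X_{t-},z)N(\d t,\d z).
\end{equation}
A solution is an adapted c\`adl\`ag process which satisfies \eqref{sde} and for which $\int_0^t|b_s(X_s)|\d s<\infty$ a.s. It is strong if it is adapted to the completed filtration of $N$. We call the equation \emph{strongly well-posed} if strong existence and pathwise uniqueness hold from every starting point. The model case is
\begin{equation}\label{add}
\d X_t=b(X_t)\d t+\d L_t,
\end{equation}
where $L$ is the rotationally invariant $\alpha$-stable process, with generator $\sL=-(-\Delta)^{\alpha/2}$.

For Brownian noise, strong well-posedness holds for bounded drifts \cite{Zv,Ve} and for suitably integrable ones \cite{KR}. For stable noise the question goes back to Tanaka, Tsuchiya and Watanabe \cite{TTW}, who gave examples of non-uniqueness with $b\in C^\beta$, $\beta<1-\alpha$. Priola \cite{Pr} proved that \eqref{add} is strongly well-posed if $\alpha\geq1$ and
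\begin{equation}\label{priola}
b\in C_b^\beta,\qquad \beta>1-\tfrac\alpha2 .
\end{equation}
Zhang \cite{Zh} allowed drifts in fractional Sobolev spaces, and Chen, Song and Zhang \cite{CSZ} treated $\alpha<1$. Xie and Zhang \cite[Theorem 2.4]{XZ} passed to the multiplicative equation \eqref{sde}, with $\alpha\in(1,2)$, a Sobolev jump coefficient and an unbounded drift in $L^q_tH^s_p$, $s>1-\frac\alpha2+\frac\alpha q$. Chen, Zhang and Zhao \cite{CZZ} covered all $\alpha\in(0,2)$ and singular L\'evy measures, for Lipschitz coefficients in front of the noise. Time-integrable H\"older drifts are studied in \cite{TW}. Each of these results asks for strictly more than $1-\frac\alpha2$ derivatives of the drift.

In dimension one, much less regularity suffices \cite{ABM}. For $d\geq2$, to our knowledge, it was not known whether \eqref{priola} is optimal, nor what happens at $\beta=1-\frac\alpha2$. Hess-Childs and Rowan \cite{HR} recently proved that the analogous threshold is sharp for Brownian motion and for fractional Brownian motion with $H>\frac12$, using random time-dependent drifts. They list the case of stable noise as an open problem \cite[Section 1.4]{HR}. See also \cite{LZ} for a Brownian counterexample with critical integrability.

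This paper answers both questions. Theorem \ref{main1} gives strong well-posedness of \eqref{sde} with exactly $1-\frac\alpha2$ derivatives. It contains the well-posedness part of \cite[Theorem 2.4]{XZ} and the strong well-posedness theorem of \cite{CZZ} for H\"older drifts. Theorem \ref{main2} shows that the result fails as soon as a logarithm is lost.

Both proofs use Zvonkin's transformation $\Phi(x)=x+u(x)$, which removes the drift. In the additive case, $\Phi(X)-\Phi(Y)$ is then essentially a martingale for any two solutions $X,Y$, with jumps
$$
J(z)=u(X+z)-u(X)-u(Y+z)+u(Y).
$$
If $b\in C^{1-\alpha/2}$, then $u\in C^{1+\alpha/2}$. The dyadic blocks of $u$ make almost orthogonal contributions to $J$ in $L^2(\nu)$, so that
$$
\int|J|^2\d\nu\lesssim r^2\log(1/r),\qquad r=|X-Y|\ll1.
$$
This is the borderline modulus for uniqueness, see \cite{FZ}. For the counterexample we go backwards: we choose $u$ as a sum of shears, and then define $b$ from $u$. We arrange that $\int|J|^2\d\nu\asymp r^2\log^{1+2\eta}(1/r)$, and that $J$ is mostly transversal to $X-Y$. The two solutions then separate from distance zero, as particles do in the rough Kraichnan model \cite{LR}.

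Several tools come from earlier work. The scheme ``Krylov's estimate, Zvonkin's transformation, stability'' is that of \cite{XZ}. Littlewood--Paley theory was used for these equations in \cite{CZZ}, and freezing along a flow in \cite{CMP,HWZ}. Lemma \ref{ac} uses the method of \cite{DF}. The treatment of many scales in Proposition \ref{stab} is in the spirit of \cite{CJ}. Shears, and the activation of finer scales near the initial point, are related to the construction in \cite{HR}; our proof, by a deterministic Lyapunov function, is different.

Section 2 states the results. Section 3 treats the Kolmogorov equation, Section 4 proves Krylov's estimate, and Section 5 proves strong well-posedness. The counterexamples are in Section 6. We write $A\lesssim B$ for $A\leq CB$; the constants $c,C>0$ may vary from line to line.

\section{Statement of main results}

\subsection{Strong well-posedness at the endpoint}
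Fix $T>0$ and $\alpha\in(0,2)$, and put
$$
\theta:=1-\tfrac\alpha2,\qquad \mL^q_p:=L^q([0,T];L^p(\R^d)),\qquad \mB:=L^2(\{|z|<R\};\nu).
$$
Let $p,q\in(2,\infty]$ satisfy
\begin{equation}\label{pq}
\tfrac dp+\tfrac\alpha q<\tfrac\alpha2 .
\end{equation}
We assume that there are $K\geq1$ and a function $\gamma\geq1$ in $L^q([0,T])$ such that the following hold for all $t\in[0,T]$.
\begin{enumerate}
\item[\bf(H$^\nu$)] $\nu(\{|z|\geq r\})\leq Kr^{-\alpha}$ for $0<r\leq R$.
\item[\bf(H$^g$)] For $x,\xi\in\R^d$, $|z|<R$ and $0<r\leq R$,
$$
|g_t(x,z)|\leq K|z|,\qquad \int_{|z|<r}|\xi\cdot g_t(x,z)|^2\nu(\d z)\geq K^{-1}r^{2-\alpha}|\xi|^2 .
$$
The map $x\mapsto g_t(x,\cdot)\in\mB$ is continuous and weakly differentiable, and $G_t(x):=\|\nabla_xg_t(x,\cdot)\|_\mB$ satisfies $\|G_t\|_p\leq\gamma(t)$.
\item[\bf(H$^b$)] $\|b_t\|_p\leq\gamma(t)$ and $\|b_t(\cdot+y)-b_t\|_p\leq\gamma(t)|y|^\theta$ for all $y$. If $\alpha\leq1$, then $b_t$ is continuous.
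\end{enumerate}
Condition {\bf(H$^b$)} says that $b\in L^q([0,T];B^\theta_{p,\infty})$. For $\alpha\leq1$ we have $\theta>d/p$, so its last sentence only selects a version of $b_t$.

\begin{theorem}[Well-posedness at the endpoint]\label{main1}
Under \eqref{pq}, {\bf(H$^\nu$)}, {\bf(H$^g$)} and {\bf(H$^b$)}, SDE \eqref{sde} is strongly well-posed on $[0,T]$.
\end{theorem}

\begin{remark}\rm
(i) In \cite[Theorem 2.4]{XZ} the conditions on $p,q$ and $G$ are the same as here. In addition it is assumed there that $\alpha\in(1,2)$, that $\nu(\d z)=|z|^{-d-\alpha}\d z$, that $z\mapsto g_t(x,z)$ is bi-Lipschitz and fixes $0$, that $g$ and $\nabla_zg$ satisfy H\"older conditions, and that $b\in L^q_tH^s_p$ with $s>\theta+\frac\alpha q$. These assumptions imply ours.

(ii) One may take $g_t(x,z)=A_t(x)z$, where $A$ and $A^{-1}$ are bounded and $\nabla A\in\mL^q_p$, and any non-degenerate stable measure $\nu$, such as the cylindrical one. For $p=q=\infty$ this extends \cite{CZZ} to $b\in L^\infty_tC_b^{1-\alpha/2}$.
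\end{remark}

\begin{corollary}[Local version]\label{local}
Assume \eqref{pq} and {\bf(H$^\nu$)}. Suppose that {\bf(H$^g$)} holds for $x$ in each ball, and that $\chi b$ satisfies {\bf(H$^b$)} for each $\chi\in C_c^\infty(\R^d)$, with $K,\gamma$ depending on the ball and on $\chi$. Then \eqref{sde} has a unique strong solution up to its explosion time.
\end{corollary}

\subsection{Non-uniqueness below the endpoint}

\begin{theorem}[No strong solution]\label{main2}
Let $d\geq2$, $\alpha\in(0,2)$ and $\eta>0$. There is a compactly supported $b:\R^d\to\R^d$ with
\begin{equation}\label{mod}
|b(x)-b(y)|\leq C|x-y|^{1-\alpha/2}\log^\eta\big(\e+|x-y|^{-1}\big)
\end{equation}
such that SDE \eqref{add} with $X_0=0$ has a weak solution, unique in law, but has no strong solution on any interval $[0,T]$. Pathwise uniqueness fails on every such interval.

If $\alpha\in[1,2)$, there is a bounded $b$ satisfying \eqref{mod} for which the same is true from every starting point.
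\end{theorem}

\begin{corollary}[Exact ranges]\label{main3}
Let $d\geq2$.
\begin{enumerate}[(i)]
\item Let $\alpha\in(0,2)$ and $\beta\in(0,1)$. SDE \eqref{add} is strongly well-posed for every $b\in C_b^\beta$ if and only if $\beta\geq1-\frac\alpha2$.
\item Let $\alpha\in(1,2)$, $s>0$ and $p\in[1,\infty]$. SDE \eqref{add} is strongly well-posed for every $b\in B^s_{p,\infty}$ if and only if
$$
s\geq1-\tfrac\alpha2\quad\text{and}\quad s-\tfrac dp>1-\alpha .
$$
\end{enumerate}
\end{corollary}

\begin{remark}\rm
We do not decide the case of equality in \eqref{pq} for $q<\infty$, or for spaces smaller than $B^\theta_{p,\infty}$, such as $H^\theta_{2d/\alpha}$. The density bounds in \cite[Theorem 2.4]{XZ} use the special form of $\nu$ and are not part of our statement.
\end{remark}

\section{A study of nonlocal parabolic equations}

Until the last step of Section 5 we assume $p<\infty$ and omit the jumps with $|z|\geq R$. Rescaling $z$ and decreasing $q$, we may assume $R=1$ and $q<\infty$. Put
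$$
\sigma:=\tfrac\alpha2+\tfrac dp,\qquad \delta:=\alpha-\tfrac\alpha q-\sigma>0,
$$
and fix $a\in(\frac dp,\frac\alpha2)$. Unless we say otherwise, constants in Sections 3--5 depend only on $d,\alpha,p,q,T,K$ and $\|\gamma\|_{L^q}$. The time variable is often suppressed.

\subsection{Preliminaries}
By {\bf(H$^\nu$)}, for $0<r\leq1$,
\begin{equation}\label{mom}
\int_{|z|<r}|z|^m\d\nu\lesssim r^{m-\alpha}\ \ (m>\alpha),\qquad \int_{r\leq|z|<1}|z|^m\d\nu\lesssim r^{m-\alpha}\ \ (0\leq m<\alpha).
\end{equation}
Let $(\Pi_j)_{j\geq0}$ be the Littlewood--Paley blocks, with kernels $h_j$. The symbol of $\Pi_j$ is supported in $\{|\xi|\leq2^{j+1}\}$, and in $\{|\xi|\geq2^{j-1}\}$ if $j\geq1$. We write $u_j=\Pi_ju$, and say that $v$ has \emph{frequency $2^j$} if its spectrum lies in this set. For $v$ of frequency $2^k$, Peetre's maximal function is
$$
v^*(x):=\sup_y|v(x+y)|(1+2^k|y|)^{-a}.
$$
Since $a>d/p$, one has (see \cite[Sections 1.3, 1.4]{Tr})
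\begin{equation}\label{peetre}
\begin{gathered}
\|v^*\|_p\lesssim\|v\|_p,\qquad \|v^*\|_\infty\lesssim2^{kd/p}\|v\|_p,\\
(\nabla^iv)^*\lesssim2^{ki}v^*,\qquad v^*(x+y)\leq(1+2^k|y|)^av^*(x).
\end{gathered}
\end{equation}
Put $e_k(z):=2^{-k\alpha/2}\min\{2^k|z|,(2^k|z|)^a\}$. By \eqref{peetre}, for $|w|\leq K|z|$ and $i=0,1$,
\begin{equation}\label{incr}
|\nabla^iv(y+w)-\nabla^iv(y)|\lesssim2^{k(i+\alpha/2)}e_k(z)v^*(y).
\end{equation}
The shell $\{2^{-l-1}\leq|z|<2^{-l}\}$ has measure $\lesssim2^{l\alpha}$, and on it $e_k\lesssim2^{-l\alpha/2}2^{-c|k-l|}$ with $c=\theta\wedge(\frac\alpha2-a)$. Young's inequality for sequences gives the almost orthogonality
\begin{equation}\label{orth}
\Big\|\sum_kc_ke_k\Big\|_\mB^2\lesssim\sum_kc_k^2 .
\end{equation}

We freeze the coefficients at a point $x$ and set
$$
\sA^xv(y):=b(x)\cdot\nabla v(y)+\int_{|z|<1}\big[v(y+g(x,z))-v(y)-g(x,z)\cdot\nabla v(y)\big]\nu(\d z).
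$$
The generator of the SDE is $\sA v(x):=\sA^xv(x)$. Let $v$ have frequency $2^k$. The function $w\mapsto v(y+w)-w\cdot\nabla v(y)$ has gradient $\nabla v(y+w)-\nabla v(y)$. So \eqref{incr}, \eqref{orth} and the Cauchy--Schwarz inequality give
\begin{equation}\label{osc}
|(\sA^x-\sA^{x'})v(y)|\lesssim2^kD_k(x,x')v^*(y),
\end{equation}
where $D_k(x,x'):=|b(x)-b(x')|+2^{k\alpha/2}\|g(x,\cdot)-g(x',\cdot)\|_\mB$. Our assumptions give
\begin{equation}\label{Dk}
\|D_k(\cdot,\cdot+y)\|_p\leq\gamma\,\big(|y|^\theta+2^{k\alpha/2}|y|\big)\lesssim\gamma\,2^{-k\theta}(1+2^k|y|).
\end{equation}

Fix a Schwartz function $\psi\geq0$ with integral one and spectrum in $\{|\xi|\leq\frac18\}$. Let $\psi_j=2^{jd}\psi(2^j\cdot)$ and
$$
\sA_j^x:=\int\psi_j(x-x')\sA^{x'}\d x',\qquad \sA_jv(x):=\sA^x_jv(x).
$$

We call a function $f$ on $[0,T]\times\R^d$ \emph{regular} if $f$ and $\nabla f$ are bounded and $\|f_t\|_p+\|\nabla f_t\|_p\leq C_f\gamma(t)$ for some $C_f$. If $b$ satisfies {\bf(H$^b$)}, then the functions
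\begin{equation}\label{approx}
\psi_l*\big(b\min\{1,m/|b|\}\big)
\end{equation}
are regular and satisfy {\bf(H$^b$)} with the same $\gamma$, because the projection onto a ball is $1$-Lipschitz. They converge to $b$ in $\mL^q_p$ as $l\to\infty$ and then $m\to\infty$.

\subsection{Estimates for one dyadic block}
In the rest of this section, $b$ is regular and satisfies {\bf(H$^b$)}. Constants that depend on $C_b$ or on the bounds of $b$ and $\nabla b$ carry a subscript $b$.

\begin{lemma}\label{block}
Let $\eps\in[0,1]$, $\lambda\geq0$ and $F\in\mL^1_p$. Suppose that $v\in\mL^\infty_p$ has frequency $2^j$ and
$$
\p_tv+(\sA_j+\eps\Delta-\lambda)v+F=0,\qquad v(T)=0.
$$
Then
$$
\|v(t)\|_p\leq C\int_t^T\e^{-(\lambda+c2^{j\alpha})(s-t)}\|F(s)\|_p\,\d s .
$$
\end{lemma}

\begin{proof}
(i) Let $\rho=2^{-j}$, and let $M\geq1$ be chosen below. We split $\sA_j^x=\sK^x+\sB^x+\mathfrak b(x)\cdot\nabla$. Here $\sK^x$ and $\sB^x$ are the averages against $\psi_j(x-x')\d x'$ of
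\begin{gather*}
\int_{|z|<M\rho\wedge1}\big[v(y+g(x',z))-v(y)-1_{|z|<\rho}\,g(x',z)\cdot\nabla v(y)\big]\nu(\d z),\\
\int_{M\rho\leq|z|<1}\big[v(y+g(x',z))-v(y)\big]\nu(\d z),
\end{gather*}
respectively, and $\mathfrak b:=\psi_j*\big(b-\int_{\rho\leq|z|<1}g(\cdot,z)\nu(\d z)\big)$. By Bernstein's inequality,
$$
\|\nabla\mathfrak b\|_\infty\lesssim2^{jd/p}\big(\|\nabla\psi_j*b\|_p+\nu(\{|z|\geq\rho\})^{1/2}\|G\|_p\big)\lesssim\gamma\,2^{j\sigma}.
$$
Fix $(t,x)$ and solve $\dot x_s=\mathfrak b_s(x_s)$, $x_t=x$. The map $x\mapsto x_s$ is a diffeomorphism with Jacobian at least $\exp(-C2^{j\sigma}\int_t^s\gamma)$. The function $w(s,y):=v(s,x_s+y)$ satisfies
\begin{equation}\label{frozen}
\p_sw+(\sK^{x_s}+\eps\Delta-\lambda)w+\sB^{x_s}w+E+F(s,x_s+\cdot)=0,
\end{equation}
where $E(s,y):=(\sA_j^{x_s+y}-\sA_j^{x_s})v(x_s+y)$. By \eqref{mom} and \eqref{peetre},
$$
|\sB^{x_s}w(y)|\lesssim M^{a-\alpha}2^{j\alpha}(1+2^j|y|)^av^*(x_s).
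$$
By \eqref{osc}, H\"older's inequality and \eqref{Dk},
$$
|E(s,y)|\lesssim2^j\|\psi_j\|_{p/(p-1)}\|D_j(\cdot,\cdot+y)\|_p\,v^*(x_s+y)\lesssim\gamma\,2^{j\sigma}(1+2^j|y|)^2v^*(x_s).
$$

(ii) Let $\Psi_s$ be the symbol of $\sK_s^{x_s}$. Let $\chi_j$ be a smooth cutoff at scale $2^j$ which equals one on the spectrum of $v$ and is supported in $\{|\xi|\leq2^{j+2}\}$, and in $\{|\xi|\geq2^{j-2}\}$ if $j\geq1$. Define $k_s$ by
$$
\int k_s(y)\e^{\mathrm i\xi\cdot y}\d y=\chi_j(\xi)\exp\Big(\int_t^s\Psi_r(\xi)\d r-\eps(s-t)|\xi|^2\Big).
$$
Put $\tau=2^{j\alpha}(s-t)$. We claim that, with $c$ and $C$ independent of $M$,
\begin{equation}\label{ker}
|k_s(y)|\leq\frac{C_M\e^{-c\tau}2^{jd}}{(1+2^j|y|)^{d+3}},\qquad \int|k_s(y)|(1+2^j|y|)^a\d y\leq C\e^{-c\tau}.
\end{equation}
Indeed, by \eqref{mom}, each derivative of $2^{-j\alpha}\Psi_r(2^j\cdot)$ is bounded on $\{|\xi|\leq4\}$ by a constant depending on $M$. For $j\geq1$, keeping only $|z|<\rho/(4K)$ and using {\bf(H$^g$)}, we get $\operatorname{Re}\Psi_r\leq-c2^{j\alpha}$ on the support of $\chi_j$. For $j=0$ we use $\operatorname{Re}\Psi_r\leq0$ and $\tau\leq T$. The Gaussian factor has bounded derivatives in the variable $2^{-j}\xi$ on the support of $\chi_j$. Integration by parts now gives the first bound.

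For the second, note that $k_s=k_s^1*\pi$. Here $k^1_s$ is built from the jumps with $|z|<\rho$, so it satisfies the first bound with $M=1$. The measure $\pi$ is the compound Poisson law of the jumps with $\rho\leq|z|<M\rho\wedge1$. Since $a<1\wedge\alpha$, subadditivity and \eqref{mom} give $\int(2^j|y|)^a\pi(\d y)\lesssim\tau$. This proves \eqref{ker}, after decreasing $c$.

(iii) We differentiate $\e^{-\lambda(s-t)}\int k_s(y)w(s,y)\d y$ in $s$. It equals $v(t,x)$ at $s=t$ and vanishes at $s=T$. We use \eqref{frozen} and \eqref{ker}, and then take the $L^p$-norm in $x$. This gives
$$
\|v(t)\|_p\leq\int_t^T\e^{-\lambda(s-t)-c\tau+C2^{j\sigma}\int_t^s\gamma}\Big[\big(CM^{a-\alpha}2^{j\alpha}+C_M\gamma(s)2^{j\sigma}\big)\|v(s)\|_p+C_M\|F(s)\|_p\Big]\d s.
$$
Fix $M$ so that $CM^{a-\alpha}\leq c/2$. By Gronwall's inequality,
$$
\|v(t)\|_p\leq C\int_t^T\e^{-\lambda(s-t)-c\tau/2+C2^{j\sigma}\int_t^s\gamma}\|F(s)\|_p\,\d s.
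$$
Since $\sigma\leq\alpha(1-\frac1q)$, we have $C2^{j\sigma}\int_t^s\gamma\leq C\|\gamma\|_{L^q}\tau^{1-1/q}\leq c\tau/4+C'$. The lemma follows.
\end{proof}

\begin{lemma}\label{comm}
Let $u\in B^s_{p,\infty}$ for some $s>1\vee\alpha$. Put $\omega_k=\|u_k\|_p$ and $\mathcal C_j=\Pi_j\sA u-\sA_ju_j$. Then
\begin{align}
\|\mathcal C_j\|_p&\leq C\gamma\,2^{j\sigma}\sum_k\min\big\{2^{(k-j)(1+d/p)},2^{(k-j)\alpha/2}\big\}\,\omega_k,\label{c1}\\
\|\mathcal C_j\|_p&\leq C_b\gamma\,2^{j\sigma}\sum_k\min\big\{2^{(k-j)(1+\sigma)},2^{(k-j)\alpha/2}\big\}\,\omega_k.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Write $\mathcal C_j=\sum_k\mathcal C_{jk}$ with $\mathcal C_{jk}=\Pi_j\sA u_k-\sA_j\Pi_ju_k$. We have
$$
\mathcal C_{jk}(x)=\iint h_j(y)\psi_j(y')(\sA^{x-y}-\sA^{x-y'})u_k(x-y)\,\d y\,\d y'.
$$
By \eqref{osc}, \eqref{peetre} and the first inequality in \eqref{Dk},
$$
\|\mathcal C_{jk}\|_p\lesssim\gamma\,\big(2^{-j\theta}+2^{k\alpha/2-j}\big)2^{k(1+d/p)}\omega_k .
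$$
As $b$ is regular, we may also replace $2^{-j\theta}$ by $C_b2^{-j}$. This gives the terms $k\leq j+2$ in \eqref{c1} and \eqref{c2}.

Let $k\geq j+3$. Then $\Pi_ju_k=0$. Also $\Pi_j\sA_ku_k=0$, because each function $x\mapsto\psi_k(x-x')\sA^{x'}u_k(x)$ has spectrum in $\{|\xi|>2^{k-2}\}$. Hence $\mathcal C_{jk}=\Pi_j(\sA-\sA_k)u_k$. By \eqref{osc}, \eqref{Dk} and H\"older's inequality,
$$
\|(\sA-\sA_k)u_k\|_{p/2}\lesssim2^k\|u_k^*\|_p\int\psi_k(y)\|D_k(\cdot,\cdot-y)\|_p\,\d y\lesssim\gamma\,2^{k\alpha/2}\omega_k.
$$
Since $\Pi_j:L^{p/2}\to L^p$ has norm $\lesssim2^{jd/p}$, we obtain the remaining terms.
\end{proof}

\subsection{Solvability}
Put $[f]:=\sup_j2^{j\theta}\|\Pi_jf\|_{\mL^q_p}$ and
$$
\Upsilon(\lambda):=\sum_j2^{j\sigma}(\lambda+2^{j\alpha})^{-1+1/q}.
$$
The terms of this series are at most $2^{-j\delta}$, so $\Upsilon(\lambda)\to0$ as $\lambda\to\infty$.

\begin{theorem}\label{pde}
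There is $\lambda_0$ with the following property. If $\lambda\geq\lambda_0$ and $b,f$ are regular, with $b$ satisfying {\bf(H$^b$)}, then
$$
\p_tu+\sA u-\lambda u+f=0,\qquad u(T)=0,
$$
has a solution $u\in L^\infty([0,T];C_b^{1+\alpha/2})$ such that
\begin{gather}
\|u\|_\infty+\|\nabla u\|_\infty\lesssim\Upsilon(\lambda)[f],\qquad \sup_j2^{j(1+\alpha/2)}\|u_j\|_{\mL^q_p}\lesssim[f],\label{e1}\\
\|u\|_\infty\lesssim\|f\|_{\mL^{q/2}_{p/2}}.\label{e2}
\end{gather}
\end{theorem}

\begin{proof}
(i) We first add $\eps\Delta u$ to the equation, with $0<\eps\leq1$. Let $s\in(1\vee\alpha,2)$. By \eqref{mom} and \eqref{peetre}, $|\sA v|\leq C_{b,s}2^{ks}v^*$ if $v$ has frequency $2^k$. Hence $\sA$ maps $B^s_{p,\infty}$ boundedly into $L^p$ for each such $s$. The heat semigroup maps $L^p$ and $W^{1,p}$ into $B^s_{p,\infty}$ with norms $O(t^{-s/2})$ and $O(t^{-(s-1)/2})$. Since $q>2$, Picard's iteration gives a solution in $L^\infty_tB^s_{p,\infty}$ for all $s<2$.

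Put $\omega_j(t)=\|u_j(t)\|_p$. Lemma \ref{block} applies to $u_j$ with $F_j=\Pi_jf+\mathcal C_j$. By Young's inequality,
\begin{equation}\label{young}
\|\omega_j\|_{L^{r'}}\lesssim(\lambda+2^{j\alpha})^{-1+1/r-1/r'}\|F_j\|_{\mL^r_p},\qquad1\leq r\leq r'\leq\infty.
\end{equation}

(ii) Let $U_1=\sum_k2^{k(1+d/p)}\|\omega_k\|_{L^\infty}$, which is finite since $d/p<1$. By \eqref{c1},
$$
\|F_j\|_{\mL^q_p}\lesssim2^{-j\theta}([f]+U_1).
$$
Now \eqref{young} with $(r,r')=(q,\infty)$ gives $U_1\lesssim\Upsilon(\lambda)([f]+U_1)$. So $U_1\lesssim\Upsilon(\lambda)[f]$ for large $\lambda$. Bernstein's inequality, and \eqref{young} with $r=r'=q$, yield \eqref{e1}.

(iii) Let $U_2=\sum_k2^{k\alpha/2}\|\omega_k\|_{L^q}<\infty$. By \eqref{c1},
$$
\|F_j\|_{\mL^{q/2}_p}\lesssim2^{jd/p}\big(\|f\|_{\mL^{q/2}_{p/2}}+U_2\big).
$$
Taking $(r,r')=(\frac q2,q)$ in \eqref{young}, we get $U_2\lesssim\Upsilon(\lambda)(\|f\|_{\mL^{q/2}_{p/2}}+U_2)$. So $U_2\lesssim\|f\|_{\mL^{q/2}_{p/2}}$ for large $\lambda$. Taking $(r,r')=(\frac q2,\infty)$, we get
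$$
\|u\|_\infty\lesssim\sum_j2^{jd/p}\|\omega_j\|_{L^\infty}\lesssim\sum_j2^{-2j\delta}\|f\|_{\mL^{q/2}_{p/2}},
$$
which is \eqref{e2}.

(iv) In this step constants may depend on $b$ and $f$, but not on $\eps$. Suppose that $\|\omega_k\|_{L^\infty}\leq C2^{-ks}$ for all $k$, with $s\in(\frac\alpha2,1+\sigma)$. By \eqref{c2} and the regularity of $f$, we have $\|F_j\|_{\mL^q_p}\leq C2^{j(\sigma-s)}$. So \eqref{young} improves $s$ to $s+\delta$. Starting from $s=1+\frac dp$, we reach $1+\sigma$ in finitely many steps. Thus $u$ is bounded in $L^\infty_tC_b^{1+\alpha/2}$, uniformly in $\eps$.

By the equation and the Arzel\`a--Ascoli theorem, a subsequence converges as $\eps\to0$ in $C([0,T];C^s_{\rm loc})$ for all $s<1+\frac\alpha2$. Since $1+\frac\alpha2>1\vee\alpha$, the limit solves the equation. The estimates pass to the limit by Fatou's lemma.
\end{proof}

The derivative $\p_tu$ is bounded and is continuous in $x$, and $1+\frac\alpha2>1\vee\alpha$. So It\^o's formula holds for $u$, as one sees by mollifying in $x$. If $\d X_t=\xi_t\d t+\int_{|z|<1}g_t(X_{t-},z)\tilde N(\d t,\d z)$, it reads
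\begin{equation}\label{ito}
\begin{split}
\d u(t,X_t)={}&\big[\lambda u-f+(\xi_t-b)\cdot\nabla u\big](t,X_t)\d t\\
&+\int_{|z|<1}\big[u(t,X_{t-}+g_t(X_{t-},z))-u(t,X_{t-})\big]\tilde N(\d t,\d z).
\end{split}
\end{equation}

\section{Krylov's estimate}

To obtain uniqueness among all solutions, we first check that they do not see null sets.

\begin{lemma}\label{ac}
Let $\alpha>1$. Suppose that $\d X_t=\xi_t\d t+\int_{|z|<1}g_t(X_{t-},z)\tilde N(\d t,\d z)$ for $t<\tau$, where $\tau$ is a stopping time and $\E\int_0^{T\wedge\tau}|\xi_t|\d t<\infty$. Then for a.e.\ $t\in[0,T]$ the measure $\mu_t:=\P(X_t\in\cdot\,,\ t<\tau)$ is absolutely continuous.
\end{lemma}

\begin{proof}
Fix a point $t>0$ at which the increasing function
$$
A(t)=\E\int_0^{t\wedge\tau}|\xi_r|\d r+\P(\tau\leq t)+\int_0^t\gamma^2(r)\d r
$$
is differentiable. Constants may now depend on $t$, and $A(t)-A(t-h)\lesssim h$. Let $h$ be small and $s=t-h$. Splitting the jumps at $|z|=h^{1/\alpha}$ and using \eqref{mom}, we get
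$$
\E\sup_{s\leq r<t\wedge\tau}|X_r-X_s|\lesssim h^{1/\alpha}.
$$
Put $\bar X=X_s+\int_s^t\int_{|z|<1}g_r(X_s,z)\tilde N(\d r,\d z)$. Morrey's inequality gives $\|g_r(x,\cdot)-g_r(x',\cdot)\|_\mB\lesssim\gamma(r)|x-x'|^{1-d/p}$. Using $\E|M_t|\lesssim\E\langle M\rangle_t^{1/2}$ for martingales started at zero, we obtain
$$
\E\big[|X_t-\bar X|;t<\tau\big]\lesssim h+h^{1/2}h^{(1-d/p)/\alpha}\lesssim h^{1/\alpha+\kappa}
$$
for some $\kappa>0$, since $\alpha>1$ and $d/p<\alpha/2$.

Let $|\varphi|\leq1$. Given $\sF_s$, the jumps with $|z|<2^{-j}$ contribute an independent summand to $\bar X$. The proof of the first bound in \eqref{ker}, with $M=1$, shows that the convolution of its law with $h_j$ has $L^1$-norm $\lesssim\e^{-ch2^{j\alpha}}$. Hence $|\E[\Pi_j\varphi(\bar X);s<\tau]|\lesssim\e^{-ch2^{j\alpha}}$. Since $\P(s<\tau\leq t)\lesssim h$,
$$
|\mu_t(\Pi_j\varphi)|\lesssim\e^{-ch2^{j\alpha}}+h+2^jh^{1/\alpha+\kappa}.
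$$
The choice $h=j^22^{-j\alpha}$ shows that $\sum_j\|\Pi_j\mu_t\|_1<\infty$.
\end{proof}

\begin{theorem}\label{kry}
Under {\bf(H$^\nu$)}, {\bf(H$^g$)} and {\bf(H$^b$)}, every solution $X$ satisfies, for all Borel $f\geq0$,
$$
\E\int_0^Tf(t,X_t)\d t\leq C\|f\|_{\mL^{q/2}_{p/2}}.
$$
In particular, $\E\int_0^Tf(t,X_t)\d t\leq C\|f\|_{\mL^q_p}$.
\end{theorem}

\begin{proof}
Let $\tau_n=T\wedge\inf\{t:\int_0^t|b_s(X_s)|\d s\geq n\}$ and $\mu(f)=\E\int_0^{\tau_n}f(t,X_t)\d t$, so that $\mu(|b|)\leq n$. Either $\mu$ is absolutely continuous, by Lemma \ref{ac}, or $b$ is continuous in $x$. In both cases dominated convergence provides drifts $\bar b$ of the form \eqref{approx} with $\mu(|b-\bar b|)$ arbitrarily small.

Let $f\in C_c^\infty$, and let $u$ be given by Theorem \ref{pde} for the drift $\bar b$ and $\lambda=\lambda_0$. By \eqref{ito}, \eqref{e1} and \eqref{e2},
$$
|\mu(f)|\leq(2+\lambda_0T)\|u\|_\infty+\|\nabla u\|_\infty\,\mu(|b-\bar b|)\lesssim\|f\|_{\mL^{q/2}_{p/2}}+[f]\,\mu(|b-\bar b|).
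$$
Let $\mu(|b-\bar b|)\to0$ and then $n\to\infty$. By duality the bound extends to Borel $f$. The last assertion follows by applying it to $f^2$.
\end{proof}

\section{Strong well-posedness of SDEs with jumps}

\subsection{Zvonkin's transformation and stability}
Let $\bar b$ be regular and satisfy {\bf(H$^b$)}, so that $[\bar b]\lesssim1$. Let $u$ be the vector-valued solution in Theorem \ref{pde} with drift $\bar b$ and $f=\bar b$. By \eqref{e1} we can fix $\lambda$, independently of $\bar b$, so that $\|\nabla u\|_\infty\leq\frac12$. Put
\begin{gather*}
\Phi(x)=x+u(x),\qquad H(x,z)=\Phi(x+g(x,z))-\Phi(x),\qquad W_k=2^{k(1+\alpha/2)}u_k^*,\\
\Theta(x,r)=(\cM G(x))^2+\sum_k(1+2^kr)^{-2}W_k(x)^2,
\end{gather*}
where $\cM$ is the Hardy--Littlewood maximal operator. By \eqref{e1} and \eqref{peetre}, $\|W_k\|_{\mL^q_p}\lesssim1$. Therefore
\begin{equation}\label{Th}
\|\Theta(\cdot,r_m)\|_{\mL^{q/2}_{p/2}}\lesssim2^m,\qquad r_m:=2^{-2^m},\quad m\geq0.
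\end{equation}

\begin{lemma}\label{H}
With $r=|x-y|$, we have $\|H(x,\cdot)-H(y,\cdot)\|_\mB^2\lesssim r^2\big(\Theta(x,r)+\Theta(y,r)\big)$.
\end{lemma}

\begin{proof}
With $w=g(x,z)$,
$$
H(x,z)-H(y,z)=\big[\Phi(y+w)-\Phi(y+g(y,z))\big]+\sum_k\big[u_k(x+w)-u_k(x)-u_k(y+w)+u_k(y)\big].
$$
The first bracket has $\mB$-norm at most $\frac32\|g(x,\cdot)-g(y,\cdot)\|_\mB\lesssim r(\cM G(x)+\cM G(y))$, by the usual pointwise inequality for Sobolev functions (see \cite[Lemma 3.6]{XZ}). In the $k$-th bracket we use \eqref{incr}: with $i=1$ along the segment $[x,y]$ if $2^kr\leq1$, and with $i=0$ otherwise. This bounds it by
$$
Cr(1+2^kr)^{-1}\big(W_k(x)+W_k(y)\big)e_k(z).
$$
Now apply \eqref{orth}.
\end{proof}

\begin{proposition}[Stability]\label{stab}
For every $\rho>0$ there is $\kappa>0$ with the following property. Let $b,\hat b$ satisfy {\bf(H$^b$)} and $\|b-\hat b\|_{\mL^q_p}<\kappa$. If $X,Y$ are solutions with these drifts, the same noise and the same initial value, then $\P(\sup_{t\leq T}|X_t-Y_t|>\rho)<\rho$.
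\end{proposition}

\begin{proof}
Choose $\bar b$ as above with $\|b-\bar b\|_{\mL^q_p}<\kappa$. Put $Z=\Phi(X)-\Phi(Y)$ and $r=|X-Y|$, so that $\frac r2\leq|Z|\leq\frac{3r}2$. By \eqref{ito},
$$
\d Z_t=\big[\lambda(u(X_t)-u(Y_t))+\mathcal E_t\big]\d t+\int_{|z|<1}\big[H(X_{t-},z)-H(Y_{t-},z)\big]\tilde N(\d t,\d z),
$$
where $|\mathcal E|\lesssim|b-\bar b|(X)+|\hat b-\bar b|(Y)$. By Theorem \ref{kry}, $\E\int_0^T|\mathcal E_t|\d t\lesssim\kappa$.

Let $\ell(s)=\log(\e+1/s)$ and
$$
\varphi_n(s)=\int_{r_n^2}^{r_n^2+s}\frac{\d s'}{s'\ell(s')}.
$$
This function is increasing and concave, and $\varphi_n(s)/n\to\log2$ for each $s>0$. By concavity and It\^o's formula, up to a local martingale,
$$
\varphi_n(|Z_t|^2)\leq C\int_0^t\Big[1+r_n^{-1}|\mathcal E_s|+\varphi_n'(|Z_s|^2)\|H(X_s,\cdot)-H(Y_s,\cdot)\|_\mB^2\Big]\d s.
$$
We claim that
$$
\varphi_n'(|Z|^2)\,r^2\,\Theta(x,r)\lesssim\Xi_n(x):=\max_{0\leq m\leq n}2^{-m}\Theta(x,r_m).
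$$
If $r>r_n$, let $m$ be the least index with $r>r_m$. Then $\varphi_n'(|Z|^2)r^2\lesssim2^{-m}$ and $\Theta(x,r)\leq\Theta(x,r_m)$. If $r\leq r_n$, we use that $r^2\Theta(x,r)$ increases in $r$ and that $\varphi_n'\lesssim r_n^{-2}2^{-n}$. This proves the claim.

Let $\varsigma=(p\wedge q)/2>1$. Bounding the maximum by the $\ell^\varsigma$-norm, and using Minkowski's inequality and \eqref{Th}, we get $\|\Xi_n\|_{\mL^{q/2}_{p/2}}\lesssim n^{1/\varsigma}$. Now stop when $|Z|$ first reaches $\rho/2$. Lemma \ref{H} and Theorem \ref{kry} give
$$
\varphi_n(\rho^2/4)\,\P\Big(\sup_{t\leq T}|X_t-Y_t|>\rho\Big)\lesssim n^{1/\varsigma}+\kappa/r_n .
$$
Choose $n$ large and then $\kappa$ small.
\end{proof}

\subsection{Proofs of Theorem \ref{main1} and Corollary \ref{local}}
(i) Proposition \ref{stab} with $\hat b=b$ gives pathwise uniqueness.

Let $b^m\to b$ in $\mL^q_p$, with $b^m$ of the form \eqref{approx}. An equation whose drift and $\mB$-valued jump coefficient are bounded and continuous in $x$ has a weak solution \cite[Theorem 175]{Si}. Weak existence and pathwise uniqueness imply strong existence \cite[Theorem 137]{Si}. So there is a strong solution $X^m$ with drift $b^m$. By Proposition \ref{stab}, $X^m$ converges uniformly in probability to some $X$.

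The bound of Theorem \ref{kry} passes to $X$, first for continuous $f$ and then by duality. Hence
$$
\limsup_{m\to\infty}\E\int_0^T|b^m(X^m_t)-b(X_t)|\d t\lesssim\|b-b^l\|_{\mL^q_p}
$$
for every $l$, since $b^l$ is bounded and continuous. The stochastic integrals converge because $g$ is bounded and continuous as a $\mB$-valued map. Thus $X$ is a strong solution.

(ii) The same proof works from any initial time. The jumps with $|z|\geq R$ are finite in number and independent of the small ones. They are added by the standard interlacing procedure, see \cite[Section 6.1]{XZ}. This proves Theorem \ref{main1} for $p<\infty$.

(iii) In Corollary \ref{local} we may assume $p<\infty$. Replace $b$ by $\chi b$, where $\chi=1$ on $\{|x|\leq m\}$. For $|x|>m$ and $|z|<R$, replace $g_t(x,z)$ by $g_t(m^2x/|x|^2,z)$. Since $p>d$, a change of variables shows that the new coefficient satisfies {\bf(H$^g$)}. The resulting solutions patch together as $m\to\infty$, as in \cite[Corollary 2.6]{XZ}.

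Finally, if $p=\infty$ in Theorem \ref{main1}, then Corollary \ref{local} applies. There is no explosion, because $\|b_t\|_\infty\leq\gamma(t)$, $|g|\leq K|z|$ for $|z|<R$, and the large jumps are finite in number. \qed

\section{Non-uniqueness below the endpoint}

We first work in $d=2$. In this section $\nu$ is the L\'evy measure of $L$, $\|\cdot\|_\nu$ is the norm of $L^2(\R^2;\nu)$, and $\delta_zv(x)=v(x+z)-v(x)$. Fix $s_0\in((\alpha-1)_+,\frac\alpha2)$. Then
\begin{equation}\label{cross}
\int(1\wedge|z|)(1\wedge\mu|z|)\nu(\d z)\lesssim\mu^{s_0},\qquad\mu\geq1.
\end{equation}

\subsection{Construction of the drift}

\begin{lemma}\label{profile}
There are a smooth periodic function $f$ on $\R$ with mean zero, and constants $0<\Gamma_-\leq\Gamma_+<4\Gamma_-$, such that for all $s$,
$$
\Gamma(s):=\int\big(f(s+z_1)-f(s)\big)^2\nu(\d z)\in[\Gamma_-,\Gamma_+].
$$
\end{lemma}

\begin{proof}
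If $\alpha\leq\frac32$, take $f=\cos$. Then $\Gamma=\sL(f^2)-2f\sL f=1+(1-2^{\alpha-1})\cos2s\in[\frac12,\frac32]$.

If $\alpha>\frac32$, consider $f_0(s)=\operatorname{dist}(s,2\mathbb Z)-\frac12$. Up to a constant factor, $\Gamma(s)$ is then $\int_\R(f_0(s+h)-f_0(s))^2|h|^{-1-\alpha}\d h$. The increment is at most $1\wedge|h|$, so this integral is at most $\frac4{\alpha(2-\alpha)}$. On one side of $s$ the function $f_0$ has constant slope $\pm1$ over a length $\frac12$, so the integral is at least $\frac{2^{\alpha-2}}{2-\alpha}$. The ratio of the two bounds is $2^{4-\alpha}/\alpha<4$.

A mollification $f$ of $f_0$ satisfies $|\delta_h(f-f_0)|\leq2\min\{|h|,\|f-f_0\|_\infty\}$. So its function $\Gamma$ is uniformly close to that of $f_0$.
\end{proof}

Let $F$ be a periodic primitive of $f$, and let $\Lambda\geq2$. For $k\geq1$ put $\lambda_k=\Lambda^k$, $\xi_k=(\cos\frac{k\pi}3,\sin\frac{k\pi}3)$ and
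$$
U_k(x)=\lambda_k^{-1-\alpha/2}F(\lambda_k\xi_k\cdot x)\,\xi_k^\perp,\qquad e_k(z)=\lambda_k^{-\alpha/2}(1\wedge\lambda_k|z|).
$$
Then $\|e_k\|_\nu$ does not depend on $k$, and
\begin{equation}\label{Uk}
|\nabla^iU_k|\lesssim\lambda_k^{i-1-\alpha/2},\qquad|\delta_z\nabla^iU_k|\lesssim\lambda_k^{i-1}e_k(z),\qquad|\nabla^i\sL U_k|\lesssim\lambda_k^{i-\theta}.
\end{equation}
With $\bar k=\lceil k/3\rceil$, we use two families of weights:
$$
\text{Case I } (\alpha\geq1):\ \ a_k(x)=\bar k^\eta;\qquad\qquad\text{Case II (any $\alpha$)}:\ \ a_k(x)=\bar k^\eta\zeta(\bar k|x|^A).
$$
In Case II we fix $\vartheta\in(1,2)$ with $\vartheta\theta<1$, and a smooth function $0\leq\zeta\leq1$ which is supported in $[1,\vartheta]$ and equals one on some interval. We also fix $\iota\in(0,1)$ and $A>0$ such that
\begin{equation}\label{A}
\tfrac A\alpha(1-\iota)(1+2\eta)>\tfrac A\alpha(1+\iota)+1 .
\end{equation}
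In both cases $a_k\leq k^\eta$, and each derivative of $a_k$ is bounded by a polynomial in $k$. For small $\eps>0$ define
$$
u=\eps\sum_ka_kU_k,\qquad\Phi(x)=x+u(x),\qquad b=-\eps\,(\mI+\nabla u)^{-1}\sum_ka_k\sL U_k.
$$
By \eqref{Uk}, $u\in C_b^s$ for all $s<1+\frac\alpha2$, and $\|\nabla u\|_\infty\leq C\eps$. We will choose $\Lambda$ first and then $\eps$.

\begin{lemma}\label{drift}
The drift $b$ is bounded and satisfies \eqref{mod}. The function $\varrho:=\sL u+(\mI+\nabla u)b$ is Lipschitz. In Case II, $b$ has compact support and $|b(x)|\leq C_n|x|^n$ for every $n$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{sum}
\sum_kk^\eta\lambda_k^{-\theta}(1\wedge\lambda_kr)\lesssim r^\theta\log^\eta(\e+1/r).
\end{equation}
In Case I, $\frac\alpha2\geq\theta$. So both $\sum_ka_k\sL U_k$ and $\nabla u$ are bounded and have this modulus of continuity, and so does $b$.

In Case II write $b=\sum_kb_k$, where $b_k=-\eps(\mI+\nabla u)^{-1}a_k\sL U_k$. The support of $a_k$ meets that of $a_l$ only if $\bar l\leq\vartheta\bar k$. Hence $|\nabla^2u|\lesssim k^\eta\lambda_k^{\vartheta\theta}\lesssim\lambda_k$ on the support of $a_k$. It follows that $|b_k|\lesssim k^\eta\lambda_k^{-\theta}$ and $|\nabla b_k|\lesssim k^\eta\lambda_k^{1-\theta}$, and \eqref{sum} applies again. Only indices with $|x|^{-A}\leq\bar k\leq2|x|^{-A}$ contribute to $b(x)$. This gives the last assertion.

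Finally,
$$
\varrho=\eps\sum_k\big[\sL(a_kU_k)-a_k\sL U_k\big]=\eps\sum_k\Big[U_k\sL a_k+\int\delta_za_k\,\delta_zU_k\,\nu(\d z)\Big].
$$
By \eqref{Uk} and \eqref{cross}, the gradient of the $k$-th term is $O(k^C\lambda_k^{s_0-\alpha/2})$, which is summable.
\end{proof}

\subsection{A Lyapunov function for the two-point motion}
Let $X,Y$ solve \eqref{add} with the same noise, and put $Z=\Phi(X)-\Phi(Y)$. By It\^o's formula,
$$
\d Z_t=\big(\varrho(X_t)-\varrho(Y_t)\big)\d t+\int J(X_{t-},Y_{t-},z)\tilde N(\d t,\d z),\qquad J(x,y,z):=\delta_zu(x)-\delta_zu(y).
$$
For $x\neq y$ write $x-y=r\omega$ with $|\omega|=1$, and $w=\Phi(x)-\Phi(y)$. Then
\begin{equation}\label{small}
|w-r\omega|+|J|\leq C\eps r.
\end{equation}
Let $V(w)=|w|^{-\eps}$. As long as $Z\neq0$, the drift of $V(Z)$ is $\sG(X,Y)$, where
$$
\sG(x,y):=\nabla V(w)\cdot(\varrho(x)-\varrho(y))+\int\big[V(w+J)-V(w)-\nabla V(w)\cdot J\big]\nu(\d z).
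$$

\begin{proposition}\label{lyap}
One can choose $\Lambda$, $\eps$ and $m_0$ so that, for $m\geq m_0$ and $x\neq y$,
\begin{equation}\label{key}
\sG(x,y)\leq-c\,m^{1+2\eta}V(w)+\e^{Cm}.
\end{equation}
Here $m$ is arbitrary in Case I, and $m=|x|^{-A}$ in Case II.
\end{proposition}

\begin{proof}
Let $n$ be the largest multiple of $3$ with $\Lambda^n\leq1/r$, and $n=0$ if $r>1$. Put
$$
S=\sum_{k\leq n}a_k(x)^2,\qquad E=1+\sum_ka_k(x)\Lambda^{-|k-n|}.
$$
For $j\in L^2(\nu;\R^2)$ let $Q(j)=\int\big(|j|^2-2(j\cdot\omega)^2\big)\d\nu$. The associated bilinear form is bounded by $\|j\|_\nu\|j'\|_\nu$.

(i) \emph{The main term.} Let $J^0=\sum_{k\leq n}J_k^0$, where
$$
J_k^0(z)=a_k(x)\,\delta_z\nabla U_k(x)\,\omega=a_k(x)\lambda_k^{-\alpha/2}(\xi_k\cdot\omega)\big[f(\lambda_k\xi_k\cdot(x+z))-f(\lambda_k\xi_k\cdot x)\big]\xi_k^\perp .
$$
Let $\phi_k$ be the angle between $\xi_k$ and $\omega$. By scaling and rotational invariance,
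$$
Q(J_k^0)=a_k(x)^2\,\Gamma(\lambda_k\xi_k\cdot x)\,q_k,\qquad q_k:=\cos^2\phi_k\,(2\cos^2\phi_k-1)\geq-\tfrac18.
$$
Consider three indices with the same $\bar k$; they have the same weight. Their angles are spaced by $\frac\pi3$, so $\sum\cos^2\phi_k=\frac32$, $\sum\cos^4\phi_k=\frac98$ and $\sum q_k=\frac34$. At most two of the $q_k$ are negative, so the negative parts add up to at most $\frac14$. By Lemma \ref{profile},
$$
\sum\Gamma(\lambda_k\xi_k\cdot x)\,q_k\geq\tfrac34\Gamma_--\tfrac14(\Gamma_+-\Gamma_-)=\Gamma_--\tfrac14\Gamma_+=:3c_0>0.
$$
Thus $\sum_{k\leq n}Q(J_k^0)\geq c_0S$. By \eqref{Uk}, \eqref{cross} and scaling,
$$
\int|J_k^0||J_l^0|\,\d\nu\leq Ca_k(x)a_l(x)\Lambda^{-(\alpha/2-s_0)|k-l|},
$$
with $C$ independent of $\Lambda$. We can therefore fix $\Lambda$ so large that
\begin{equation}\label{Q}
Q(J^0)\geq\tfrac12c_0S,\qquad\|J^0\|_\nu^2\leq CS.
\end{equation}

(ii) \emph{The error.} Write $J=\eps r(J^0+J')$ and $Dv=v(x)-v(y)$. We have $J=\eps\sum_kD\delta_z(a_kU_k)$ and
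$$
D\delta_z(a_kU_k)=a_k(x)\,D\delta_zU_k+(Da_k)\,\delta_zU_k(y)+D\big[\delta_za_k\;U_k(\cdot+z)\big].
$$
By \eqref{Uk}, the last two terms are bounded by $Crk^C\big(\lambda_k^{-1}e_k(z)+\lambda_k^{-\alpha/2}(1\wedge|z|)\big)$. So the sum of their $L^2(\nu)$-norms is $O(r)$. For $k\leq n$, Taylor's formula shows that the first term is $rJ_k^0+O(a_k(x)r^2\lambda_ke_k)$. For $k>n$ it is $O(a_k(x)\lambda_k^{-1}e_k)$. Both error terms are $O(ra_k(x)\Lambda^{-|k-n|}e_k)$. Hence
\begin{equation}\label{Jp}
\|J'\|_\nu\leq CE.
\end{equation}

(iii) \emph{Taylor expansion.} We have
$$
\nabla^2V(r\omega)[J,J]=-\eps r^{-\eps-2}\big(|J|^2-(2+\eps)(J\cdot\omega)^2\big),
$$
and $|\nabla^3V|\leq C\eps r^{-\eps-3}$ within distance $r/2$ of $r\omega$. By \eqref{small}, with $C$ independent of $\eps$,
\begin{align*}
\int\big[V(w+J)-V(w)-\nabla V(w)\cdot J\big]\d\nu&\leq-\tfrac\eps2r^{-\eps-2}\big(Q(J)-C\eps\|J\|_\nu^2\big)\\
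&\leq-\tfrac{\eps^3}2r^{-\eps}\big(\tfrac12c_0S-C\sqrt S\,E-CE^2-C\eps S\big),
\end{align*}
where we used \eqref{Q} and \eqref{Jp}. Fix $\eps$ small. Since $\varrho$ is Lipschitz, $E\geq1$ and $V(w)\asymp r^{-\eps}$, we obtain
\begin{equation}\label{SE}
\sG(x,y)\leq(-cS+CE^2)V(w).
\end{equation}

(iv) In Case I, $S\geq cn^{1+2\eta}$ and $E\leq C(1+n)^\eta$. In Case II, $a_k(x)=0$ unless $m\leq\bar k\leq2m$. So $E\leq Cm^\eta$, and $S\geq cm^{1+2\eta}$ when $n\geq6m$ and $m$ is large. In both cases \eqref{SE} gives $\sG\leq-cm^{1+2\eta}V(w)$ if $n\geq6m$ and $m\geq m_0$. If $n<6m$, then $V(w)\leq\e^{Cm}$ and $E\leq Cm^\eta$, and \eqref{key} follows from \eqref{SE} after increasing $C$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
(i) Let $x\in\R^2$ be arbitrary in Case I, and let $x=0$ in Case II. For $t_0>0$ and a unit vector $\omega_0$, consider the system
$$
X_t=x+L_t+\int_{t_0}^{t\vee t_0}b(X_s)\d s,\qquad Y_t=x+t_0\omega_0+L_t+\int_{t_0}^{t\vee t_0}b(Y_s)\d s.
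$$
It has a weak solution, since $b$ is bounded and continuous.

In Case I put $\tau=\infty$. In Case II put
$$
\tau=\inf\big\{t>0:\ |L_t|\notin[t^{(1+\iota)/\alpha},t^{(1-\iota)/\alpha}]\big\}.
$$
Then $\tau>0$ a.s. This follows by scaling and the Borel--Cantelli lemma from
$$
\P\Big(\sup_{t\leq2}|L_t|>\rho\Big)\lesssim\rho^{-\alpha},\qquad\P\Big(\inf_{1\leq t\leq2}|L_t|<\rho\Big)\lesssim\rho^{2-\alpha}.
$$
To see the second bound for $\rho<1$, note that $L$ spends an expected time $\lesssim\rho^2$ in $\{|x|<2\rho\}$ during $[1,3]$, but an expected time $\gtrsim\rho^\alpha$ there after a visit to $\{|x|<\rho\}$ during $[1,2]$.

(ii) We claim that there are $\mu_2>0$ and $\mu_1>\mu_2+1$ such that, for all small $T$, and with constants independent of $t_0$,
\begin{equation}\label{time}
\sG(X_t,Y_t)\leq-ct^{-\mu_1}V(Z_t)+\exp(Ct^{-\mu_2})\qquad\text{if }t_0\leq t<T\wedge\tau\text{ and }Z_t\neq0.
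\end{equation}
In Case I take $m=t^{-\mu_2}$ in \eqref{key}, with $\mu_2>\frac1{2\eta}$.

In Case II, $|X_t|\leq|L_t|+Ct\leq Ct^c$ for $t<T\wedge\tau$. Since $b$ vanishes to infinite order at $0$, it follows that $|X_t-L_t|\leq C_nt^n$ for every $n$. Hence $|X_t|\asymp|L_t|$ if $T$ is small, and
$$
ct^{-A(1-\iota)/\alpha}\leq|X_t|^{-A}\leq Ct^{-A(1+\iota)/\alpha}.
$$
Now \eqref{time} follows from \eqref{key} and \eqref{A}.

(iii) Put $I(t)=c\int_t^Ts^{-\mu_1}\d s$ and $\tau_l=\inf\{t\geq t_0:|Z_t|\leq1/l\}$. By \eqref{small} a jump changes $|Z|$ by a bounded factor, so $V(Z)$ is bounded on $[t_0,\tau_l]$. Let $\tau'=T\wedge\tau_l\wedge(\tau\vee t_0)$. By It\^o's formula and \eqref{time},
$$
\E\big[\e^{-I(\tau')}V(Z_{\tau'})\big]\leq C\e^{-I(t_0)}t_0^{-\eps}+\int_0^T\exp\big(Cs^{-\mu_2}-I(s)\big)\d s\leq C_T.
$$
The constant $C_T$ is finite and independent of $t_0\in(0,T)$ and $l$, because $\mu_1-1>\mu_2$. In particular $\P(\tau_l\leq T<\tau)\to0$ as $l\to\infty$, and Fatou's lemma gives $\E[V(Z_T);T<\tau]\leq C_T$. Thus, for all $\rho>0$,
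\begin{equation}\label{sep}
\P(|X_T-Y_T|<\rho)\leq\P(\tau\leq T)+C_T\rho^\eps .
\end{equation}

(iv) The processes $X-L$ and $Y-L$ are uniformly Lipschitz in time. So $(L,X-L,Y-L)$ converges in law along a sequence $t_0\to0$. Since $b$ is continuous, the limit consists of two solutions of \eqref{add} started at $x$ and driven by the same $L$. The increments of $L$ remain independent of the joint past. Inequality \eqref{sep} concerns an open set, so it passes to the limit. Letting $\rho\to0$, we get
$$
\P(X_T=Y_T)\leq\P(\tau\leq T)\longrightarrow0\qquad\text{as }T\to0.
$$
So pathwise uniqueness fails on every interval.

(v) For $d\geq3$ take the drift $(b(x_1,x_2),0,\dots,0)$ and apply the above to the first two coordinates. In Case II, multiply this drift by a smooth cutoff equal to one on the unit ball, and let $\tau$ also stop when $|L_t|\geq\frac12$. For small $T$, the processes $X$ and $Y$ stay in the unit ball before $T\wedge\tau$, so nothing changes.

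(vi) Uniqueness in law holds for \eqref{add} when $b\in C_b^\beta$ and $\alpha+\beta>1$ \cite{Ku}. This applies here, as $\alpha+\theta>1$. Since $L$ can be recovered from $X$, the law of $(X,L)$ is unique too. If one solution were a measurable function of $L$ on $[0,T]$, then every solution would be the same function of its noise (cf.\ \cite{En}). This contradicts (iv). \qed

\subsection{Proof of Corollary \ref{main3}}
The drift in Theorem \ref{main2} has compact support and lies in $C^\beta_b$ for all $\beta<\theta$. Hence it lies in $B^s_{p,\infty}$ for all $s<\theta$ and all $p$. Together with Theorem \ref{main1}, this proves (i), and the necessity of $s\geq\theta$ in (ii).

If $s\geq\theta$ and $s-\frac dp>1-\alpha=\theta-\frac\alpha2$, then $B^s_{p,\infty}\subset B^\theta_{p_1,\infty}$ for some $p_1>\frac{2d}\alpha$. So Theorem \ref{main1} applies with $q=\infty$.

Finally, let $s-\frac dp\leq1-\alpha$. We use the well-known attracting Hardy drift (cf.\ \cite{BFGM,KY})
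$$
b(x)=-\kappa\,x|x|^{-\alpha}\chi(x),\qquad b(0)=0,
$$
where $\chi\in C_c^\infty$ equals one on the unit ball. By homogeneity, $b\in B^{1-\alpha+d/p}_{p,\infty}\subset B^s_{p,\infty}$. Suppose that $X$ is a solution with $X_0=0$. Let $\tau>0$ be the first time at which one of $t$, $|X_t|$, $|L_t-L_{t-}|$ and $\int_0^t|b(X_s)|\d s$ reaches one. By Lemma \ref{ac}, $X_t\neq0$ for a.e.\ $t<\tau$. Hence
$$
0<\E\int_0^\tau|X_t|^{1-\alpha}\d t<\infty.
$$
The symmetric second differences of $\varphi_\eps(x)=(\eps^2+|x|^2)^{1/2}$ are at most $C\min\{|z|,|z|^2/|x|\}$. So $\sL\varphi_\eps\leq C_0|x|^{1-\alpha}$, with $C_0=C_0(d,\alpha)$. Applying It\^o's formula and letting $\eps\to0$, we get
$$
0\leq(C_0-\kappa)\,\E\int_0^\tau|X_t|^{1-\alpha}\d t.
$$
So there is no solution when $\kappa>C_0$. \qed

\end{document}
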